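\documentclass[12pt,a4paper]{amsart}

\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumitem}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Sat}{\operatorname{Sat}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
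\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\vep}{\varepsilon}

\title[Equilibrium states for Lorenz attractors in the $C^r$ topology]{Equilibrium states for Lorenz attractors in the $C^r$ topology and without a pressure gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study equilibrium states of Lorenz (sectional-hyperbolic) attractors in arbitrary dimension. For each $1\le r\le\infty$ we find a $C^r$ open and dense set of vector fields for which, on every Lorenz attractor, every H\"older potential has at most one equilibrium state giving no mass to the singularities. In particular the measure of maximal entropy is unique. Pacifico, Yang and Yang proved uniqueness for $r=1$ under a pressure gap at the singularities. We also prove their conjecture on what happens when the gap fails, and we show that $C^r$ open and densely every Lorenz attractor is robustly transitive.
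\end{abstract}

\maketitle

\section{Introduction and statement}

The attractor found by Lorenz~\cite{Lo63} is the basic example of a chaotic flow in which regular orbits accumulate on a singularity. In dimension three much of its theory can be reduced to interval maps through the geometric model~\cite{GW79}. In higher dimensions the topological theory rests on connecting lemmas, which are available only in the $C^1$ topology, and the results on uniqueness of equilibrium states inherit this restriction. Our purpose is to remove it, and at the same time to allow all H\"older potentials.

Let $\bM$ be a closed Riemannian manifold. For $r\in\{1,2,\dots,\infty\}$ let $\sX^r(\bM)$ be the space of $C^r$ vector fields with the $C^r$ topology. We write $\varphi_t$ for the flow of $X$, $x_t=\varphi_t(x)$, and $\Sing(X)$ for the set of zeros of $X$. All other points are \emph{regular}. A compact invariant set $\Lambda$ is a \emph{Lorenz attractor} if, as in~\cite{PYYb}:
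\begin{enumerate}
\item $\Lambda$ is \emph{sectional-hyperbolic}: its singularities are hyperbolic, and there is a dominated splitting $T_\Lambda\bM=E^s\oplus E^{cu}$, $\dim E^{cu}\ge2$, such that $D\varphi_t$ contracts $E^s$ and expands the area of all $2$-planes in $E^{cu}$, both at a uniform exponential rate;
\item $\Lambda$ is \emph{transitive}: $\Lambda=\omega(x)$ for some $x\in\Lambda$;
\item $\Lambda$ is \emph{attracting}: $\Lambda=\bigcap_{t\ge0}\varphi_t(U)$ for some trapping region $U$.
\end{enumerate}
By a \emph{trapping region} we mean a compact smooth domain along whose boundary the vector field points strictly inward. Smoothness is no restriction~\cite{Wi}.

The pressure of a continuous function $\phi:\Lambda\to\RR$ is
\[
P(\phi)=\sup_\mu\Big(h_\mu(\varphi_1)+\int\phi\,d\mu\Big),
\]
where $\mu$ runs over the invariant probabilities on $\Lambda$, and the maximizers are the \emph{equilibrium states} of $\phi$. The flow on $\Lambda$ is entropy expansive~\cite[Theorem A]{PYY}, so equilibrium states exist~\cite{B72}.

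Pacifico, Yang and Yang announced in~\cite{PYYa}, and proved in~\cite{PYYb}, that for a $C^1$ open and dense set of vector fields the equilibrium state is unique whenever $\phi$ is H\"older and has the \emph{pressure gap}
\begin{equation}\label{e.gap}
\phi(\sigma)<P(\phi)\quad\text{for all }\sigma\in\Sing(X)\cap\Lambda .
\end{equation}
Our main result holds in every $C^r$ topology and does not need \eqref{e.gap}.

\begin{main}\label{m.A}
For every $1\le r\le\infty$ there is a $C^r$ open and dense set $\cR^r\subset\sX^r(\bM)$ with the following property. If $X\in\cR^r$, $\Lambda$ is a Lorenz attractor of $X$ and $\phi:\Lambda\to\RR$ is any H\"older continuous function, then $\phi$ has at most one equilibrium state $\mu$ with $\mu(\Sing(X))=0$.

Thus the ergodic equilibrium states are the point masses at the singularities with $\phi(\sigma)=P(\phi)$, and at most one other measure. If \eqref{e.gap} holds, there is exactly one equilibrium state.
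\end{main}

Lorenz attractors have positive entropy~\cite[Theorem C]{PYY}, so $\phi\equiv0$ satisfies \eqref{e.gap}.

\begin{maincor}
For every $1\le r\le\infty$ and every $X\in\cR^r$, each Lorenz attractor of $X$ has exactly one measure of maximal entropy.
\end{maincor}

Theorem~\ref{m.A} is the combination of an ergodic statement and a topological one. The \emph{weak stable leaf} of a point is the union of the strong stable leaves through its orbit (see Section~\ref{s.leaves}). Let $\Lambda^*$ be the set of regular points of $\Lambda$ whose weak stable leaf accumulates on every point of $\Lambda$. The ergodic statement needs no genericity.

\begin{main}\label{m.erg}
Let $\Lambda$ be any Lorenz attractor of any $C^1$ vector field. Then $\Lambda^*$ is an invariant, open and dense subset of $\Lambda$, and every H\"older potential has at most one equilibrium state $\mu$ with $\mu(\Lambda^*)=1$. In particular, at most one ergodic equilibrium state has full support.
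\end{main}

This settles the conjecture stated in the introduction of~\cite{PYYb}.

\begin{maincor}\label{m.conj}
Let $\Lambda$ be a Lorenz attractor of a $C^1$ vector field. Suppose that $\Lambda$ contains a periodic orbit $\gamma$ such that $W^s(\gamma)$ is dense in $\Lambda$ and $W^u(\gamma)$ meets the strong stable leaf of every regular point of $\Lambda$. Then every H\"older potential has at most one non-atomic ergodic equilibrium state.
\end{maincor}

The topological statement is the following.

\begin{main}\label{m.top}
For every $1\le r\le\infty$ there is a $C^r$ open and dense set $\cR^r\subset\sX^r(\bM)$ such that every $X\in\cR^r$ has only hyperbolic singularities, and every Lorenz attractor $\Lambda$ of $X$ satisfies $\Lambda^*=\Lambda\setminus\Sing(X)$. Moreover $\Lambda$ is a homoclinic class and is $C^1$ robustly transitive.
\end{main}

Theorem~\ref{m.A} follows at once from Theorems~\ref{m.erg} and~\ref{m.top}, because almost every ergodic component of an equilibrium state is an equilibrium state.

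Let us compare these results with the closest earlier work. Regular equilibrium states in dimension three were treated by Leplaideur~\cite{Le}. The theorem of~\cite{PYYb} was extended to star flows in~\cite{PYYc}, again $C^1$ densely and under \eqref{e.gap}. Recently Li and Liu~\cite{LL}, and independently Buzzi, Crovisier, Lima, Luo and Yang~\cite{BCLLY}, constructed symbolic dynamics for $C^{1+\beta}$ flows with singularities. It gives at most one regular equilibrium state in each homoclinic class of hyperbolic measures, with no gap assumption. For $C^{1+\beta}$ vector fields, Corollary~\ref{m.conj} and the uniqueness in Theorem~\ref{m.erg} can be derived from this. The coding does not apply to $C^1$ vector fields, and it does not say how many homoclinic classes of measures an attractor carries. In arbitrary dimension, that information comes from the work of Crovisier and Yang~\cite{CY} and its refinement in~\cite{PYYb}, which give the case $r=1$ of Theorem~\ref{m.top} by means of the $C^1$ connecting lemma. (For $C^r$ robustness in dimension three see~\cite{MP}.) A $C^1$ open and dense set need not be $C^r$ dense. To our knowledge Theorem~\ref{m.A} is new for every $r$, and when $r\ge2$ and $\dim\bM\ge4$ it is new even for $\phi\equiv0$.

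There are two new ingredients. The first is a uniqueness criterion that uses specification but no pressure gap (Section~\ref{s.crit}). The second is a $C^r$ small perturbation along the unstable manifold of a singularity, which takes the place of the connecting lemma (Section~\ref{s.generic}). Sections~\ref{s.leaves} and~\ref{s.spec} describe the weak stable leaves and verify the hypothesis of the criterion.

\section{A criterion for uniqueness with no pressure gap}\label{s.crit}

In this section $(\varphi_t)$ is a continuous flow on a compact metric space $\Lambda$, and $\phi$ is continuous. We write
\[
\Phi(x,t)=\int_0^t\phi(x_s)\,ds,\qquad d_t(x,y)=\max_{0\le s\le t}d(x_s,y_s).
\]

\begin{definition}\label{d.spec}
A compact set $A\subset\Lambda$ has \emph{specification with bounded loss} if for every $\delta>0$ there is $\tau\ge1$ with the following property. Given points $x^1,\dots,x^k\in A$ and real numbers $n_1,\dots,n_k\ge4\tau$ with $x^j_{n_j}\in A$, there are $y\in\Lambda$ and times $0=s_0<s_1<\dots<s_k$ such that
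\begin{enumerate}[label=(\alph*)]
\item $|s_j-s_{j-1}-n_j|\le\tau$ for all $j$;
\item $d(y_{s_{j-1}+u},x^j_u)<\delta$ for all $j$ and all $u\in[\tau,n_j-\tau]$;
\item $\Phi(y,s_k)\ge\sum_j\Phi(x^j,n_j)-k\tau$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{t.crit}
If the flow is entropy expansive and $A$ has specification with bounded loss, then at most one ergodic equilibrium state of $\phi$ gives positive measure to $A$.
\end{theorem}

In contrast with the criteria of Climenhaga and Thompson~\cite{CT16} and of~\cite{PYYd}, nothing is assumed about the pressure of the remaining orbit segments. We glue segments that are alternately typical for two equilibrium states, and gain pressure from the freedom in choosing when to switch. This idea comes from Pavlov~\cite{Pa} and Climenhaga and Pavlov~\cite{CP}, and Lemma~\ref{l.upper}(1) goes back to Bowen~\cite{B74}. The step that replaces the pressure gap is Lemma~\ref{l.lower}.

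Suppose that $\mu_1\ne\mu_2$ are ergodic equilibrium states with $\mu_i(A)>0$. Subtracting a constant from $\phi$, we assume $P(\phi)=0$. An ergodic measure of a flow is ergodic for $\varphi_t$ for all but countably many $t$~\cite{PS}. After a linear change of time we may therefore assume that both measures are ergodic for $f=\varphi_1$.

Let $\vep_0$ be a scale of entropy expansiveness for $f$, and let $B_n(x,\vep)$ denote the Bowen balls of $f$. By~\cite[Proposition 2.2]{B72}, for all $\vep,\beta>0$ there is $C_{\vep,\beta}$ such that
\begin{equation}\label{e.hexp}
\text{any set of $d_n$-diameter $<\vep_0$ is covered by $C_{\vep,\beta}\,e^{\beta n}$ balls $B_n(\cdot,\vep)$.}
\end{equation}
Choose a continuous $\psi$ with $\int\psi\,d\mu_1=0$ and $\int\psi\,d\mu_2=1$. Fix $\delta<\vep_0/10$ such that $\psi$ varies by less than $1/10$ between points at distance at most $10\delta$. Let $\tau$ be given by Definition~\ref{d.spec}.

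For each integer $n\ge1$, select points of the compact set $A\cap f^{-n}A$ one after another. Each new point maximizes $\Phi(\cdot,n)$ among the points at $d_n$-distance at least $5\delta$ from those already selected. The process stops with a finite set $E_n$. Sending $x$ to the first selected point at distance less than $5\delta$ defines a Borel map $\pi_n:A\cap f^{-n}A\to E_n$ with
\begin{equation}\label{e.pi}
d_n(x,\pi_nx)<5\delta,\qquad \Phi(\pi_nx,n)\ge\Phi(x,n).
\end{equation}
A \emph{word} of length $n$ is a pair $(x,n)$ with $x\in E_n$. Its \emph{weight} is $w(x,n)=e^{\Phi(x,n)}$, and the weight of a set of words is the sum of the weights. A word is \emph{$(i,R)$-typical} if the average of $\psi(x_s)$ over each subinterval of $[0,n]$ of length $R$ is within $1/5$ of $\int\psi\,d\mu_i$.

\begin{lemma}\label{l.upper}
There is $C_1\ge1$ such that:
\begin{enumerate}
\item for every $n$, the set of words of length $n$ has weight at most $C_1$;
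\item if $R\ge10\tau$ and, for $i=1,2$, $\cT_i$ is a finite set of $(i,R)$-typical words of length at least $10R$, then $w(\cT_1)w(\cT_2)\le C_1R^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) we may assume $n\ge4\tau$, and we let $\cT_1=\cT_2$ be the set of words of length $n$. In both cases consider, for even $k$, all $k$-tuples of words taken alternately from $\cT_1$ and $\cT_2$. The weight of a tuple is the product of the weights of its words. For each tuple fix $y$ and $(s_j)$ as in Definition~\ref{d.spec}. Call two tuples \emph{close} if $\lceil s_k\rceil=\lceil s_k'\rceil=:t$ and $d_t(y,y')<\delta$.

In case (2), close tuples satisfy $|s_j-s'_j|\le2R$ for all $j$. Otherwise take the first $j$ for which this fails. Then $0<j<k$ and, say, $s'_j>s_j+2R$, while $s'_{j-1}\le s_{j-1}+2R\le s_j$. During $[s_j+\tau,s_j+\tau+R]$ the orbit of $y$ follows word $j+1$ of the first tuple, and the orbit of $y'$ follows word $j$ of the second. So pieces of a $(1,R)$-typical and a $(2,R)$-typical word stay $3\delta$-close for time $R$. This gives $1\le\frac15+\frac15+\frac1{10}$, which is false. Hence $|n_j-n_j'|\le5R$. Among the tuples close to a given one, each length $n'_j$ therefore takes at most $m$ values, where $m=11R$ in case (2) and $m=1$ in case (1).

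Choose $\theta>0$ with $d(x_s,x)<\delta$ for all $x$ and all $|s|\le\theta$. Classify the tuples close to a given one by the numbers $n'_j$ and $\lfloor s'_j/\theta\rfloor$, $1\le j\le k$. By (a) there are at most $(m(2\tau/\theta+3))^k$ classes. By (b), the $j$-th words of two tuples in one class are at distance less than $5\delta$ during $[\tau,n'_j-\tau]$. Partition $\Lambda$ into $m_0$ sets of $d_\tau$-diameter less than $\delta$. If the two words lie in the same piece at time $0$, and also at time $n'_j-\tau$, then they are equal, since $E_{n'_j}$ is $5\delta$-separated. Thus at most $(Cm)^k$ tuples are close to a given one, where $C=m_0^2(2\tau/\theta+3)$.

The integer $t$ lies in $[k,bk]$ for some $b$ independent of $k$. Take the value of $t$ that carries the largest total weight. Among the tuples with this value, repeatedly pick one of largest weight and discard those close to it. By (c), the points $y$ of the picked tuples form a $(t,\delta)$-separated set with
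\[
\sum_y e^{\Phi(y,t)}\ \ge\ \frac{e^{-k\tau-\|\phi\|}}{bk\,(Cm)^k}\,\big(w(\cT_1)w(\cT_2)\big)^{k/2}.
\]
Since $P(\phi)=0$, the left side is at most $e^{o(k)}$. Letting $k\to\infty$ gives $w(\cT_1)w(\cT_2)\le(Ce^\tau m)^2$.
\end{proof}

Now let $\mu$ be $\mu_1$ or $\mu_2$, so that $h:=h_\mu(f)=-\int\phi\,d\mu$. We mark each visit to $A$ independently with probability $p\in(0,1)$. To be precise, let $\nu_p$ be the Bernoulli measure on $\{0,1\}^\ZZ$ with $\nu_p(\omega_0=1)=p$. The product of $f$ and the shift is ergodic for $\mu\times\nu_p$. Let $\hat\mu$ be the normalized restriction of this measure to $\hat A=A\times\{\omega_0=1\}$. Let $N$ be the first return time to $\hat A$, and $F$ the first return map, which is ergodic. By Kac's formula,
\begin{equation}\label{e.kac}
\bar N:=\int N\,d\hat\mu=\frac1{p\mu(A)},\qquad \int\Phi(x,N)\,d\hat\mu=-h\bar N .
\end{equation}
Let $q$ be the distribution under $\hat\mu$ of the word $\xi(x,\omega)=(\pi_Nx,N)$.

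\begin{lemma}\label{l.lower}
There is $c>0$, independent of $p$, such that every set $\cT$ of words with $q(\cT)\ge1/2$ has $w(\cT)\ge c/p$.
\end{lemma}

\begin{proof}
The entropy $H=-\sum q\log q$ is finite, because $N$ is integrable and $\#E_n$ grows at most exponentially. We first show that
\begin{equation}\label{e.H}
H\ge h\bar N+\log(1/p).
\end{equation}
Fix $\beta>0$. By the Brin--Katok theorem~\cite{BK} there are $\vep>0$, $n_0$ and $G\subset A$ with $\mu(G)\ge\frac34\mu(A)$ such that $\mu(B_n(x,2\vep))\le e^{-n(h-\beta)}$ for $x\in G$ and $n\ge n_0$. By \eqref{e.hexp}, a subset of $G$ of $d_n$-diameter at most $10\delta$ then has measure at most $C_{\vep,\beta}e^{-n(h-2\beta)}$. Let $N_k$ be the $k$-th return time. By the ergodic theorem for $F$, for large $k$ the conditions
\[
x\in G,\qquad |N_k-k\bar N|\le\beta k,\qquad \prod_{j=0}^{k-1}q(\xi\circ F^j)\ge e^{-k(H+\beta)}
\]
hold together on a set of $\hat\mu$-measure at least $1/2$. At most $e^{k(H+\beta)}$ sequences $(\xi\circ F^j)_{j<k}$ occur on this set. Each of them determines $n=N_k$, confines $x$ to a set of $d_n$-diameter at most $10\delta$, and forces $\omega$ to equal $1$ at $k$ prescribed positive times. Hence
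\[
\frac12\le e^{k(H+\beta)}\,p^k\,\frac{C_{\vep,\beta}}{\mu(A)}\max_{|n-k\bar N|\le\beta k}e^{-n(h-2\beta)}.
\]
Letting $k\to\infty$ and then $\beta\to0$ proves \eqref{e.H}.

By \eqref{e.pi}, \eqref{e.kac} and \eqref{e.H} we have $\sum q\log(w/q)\ge\log(1/p)$. Put $\tilde w(x,n)=pe^{-pn}w(x,n)$. Then $\sum q\log(\tilde w/q)\ge-1/\mu(A)$, and the total $\tilde w$-weight of all words is at most $C_1$ by Lemma~\ref{l.upper}(1). Jensen's inequality, applied on $\cT$ and on its complement, gives
\[
-\frac1{\mu(A)}\le q(\cT)\log\tilde w(\cT)+\log C_1+\log2 .
\]
Therefore $p\,w(\cT)\ge\tilde w(\cT)\ge(2C_1e^{1/\mu(A)})^{-2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.crit}]
Take $c$ valid for both measures. Fix $0<\kappa\le1/80$ with $C_1\kappa^2<c^2$, and put $R=\kappa/p$. Let $\cT_i$ be the set of $(i,R)$-typical words with length between $10R$ and $8/(p\mu_i(A))$.

Take $\mu=\mu_i$. Then $\hat\mu(N<10R)\le10Rp\le1/8$ and $\hat\mu(N>8\bar N)\le1/8$. By the ergodic theorem, for almost every $x$,
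\[
\max_{0\le t\le8\bar N}\Big|\int_0^t\psi(x_s)\,ds-t\int\psi\,d\mu_i\Big|=o(1/p)\qquad\text{as }p\to0 .
\]
The law of $x$ under $\hat\mu$ does not depend on $p$. So, with probability tending to one, all averages of $\psi(x_s)$ over intervals of length $R$ in $[0,8\bar N]$ are within $1/10$ of $\int\psi\,d\mu_i$. If this holds and $N\le8\bar N$, then $\xi$ is $(i,R)$-typical by \eqref{e.pi}.

Hence $q(\cT_i)\ge1/2$ and $R\ge10\tau$ for small $p$. The two lemmas give $c^2/p^2\le w(\cT_1)w(\cT_2)\le C_1\kappa^2/p^2$, contrary to the choice of $\kappa$.
\end{proof}

\section{The weak stable leaves}\label{s.leaves}

A \emph{quasi-attractor} is a chain transitive compact invariant set that has a basis of neighborhoods made of trapping regions. Every Lorenz attractor is one. In this section $\Lambda$ is a sectional-hyperbolic quasi-attractor of $X\in\sX^1(\bM)$. The flow of another vector field $Y$ is denoted by $\varphi^Y_t$.

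\subsection{Standard facts}\label{ss.facts}
We use the following known properties.
\begin{enumerate}[label=(F\arabic*)]
\item $X(x)\in E^{cu}_x$ for all $x\in\Lambda$. At each singularity $\sigma\in\Lambda$ we have $E^{cu}_\sigma=E^c_\sigma\oplus E^u_\sigma$, where $\dim E^c_\sigma=1$, the stable space is $E^s_\sigma\oplus E^c_\sigma$, and $E^u_\sigma\neq0$ is the unstable space. Also $W^s(\sigma)$ contains a regular orbit of $\Lambda$. See~\cite[Section 2]{CY} and~\cite{PYY}.
\item $\Lambda$ contains a periodic orbit $\gamma$~\cite{ALM,PYY}. It is hyperbolic, and $W^u(\gamma)$ is contained in $\Lambda$ and tangent to $E^{cu}$.
\item There are a neighborhood $U_0$ of $\Lambda$ and a $C^1$ neighborhood $\cU$ of $X$ such that, for $Y\in\cU$, $U_0$ is a trapping region whose maximal invariant set is sectional-hyperbolic. Each $x\in U_0$ has a local strong stable leaf $\cF^s_Y(x)$. These are $C^1$ discs of uniform size and of dimension $\dim E^s$, which depend continuously on $(x,Y)$ in the $C^1$ topology. They are plaques of an invariant foliation, and the flow contracts them exponentially~\cite{HPS,AM}.
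\item Extend $E^s$ and $E^{cu}$ continuously to $U_0$. The leaves are nearly tangent to $E^s$. There are a thin cone field $\cC$ around $E^{cu}$ and $t_0,\lambda>0$ such that, for $t\ge t_0$ and $Y\in\cU$, $D\varphi^Y_t$ maps $\cC$ into itself and multiplies the area of each $2$-plane in $\cC$ by at least $e^{\lambda t}$~\cite[Section 4.1]{CY}.
\end{enumerate}
We shrink $\cU$ when needed, and we omit the index $Y$ when $Y=X$.

Around each singularity $\sigma\in\Lambda$ take coordinates $(x^-,x^+)$ along the stable and unstable spaces, with adapted Euclidean norms, and a small box $Q_\sigma=\{|x^-|\le\eta_0,\ |x^+|\le\eta_0\}$. The boxes are disjoint. Each $Y\in\cU$ points strictly inward on the face $|x^-|=\eta_0$ and strictly outward on the \emph{exit face} $|x^+|=\eta_0$. The points whose forward orbit stays in $Q_\sigma$ form a compact $C^1$ disc $W^s_\loc(\sigma_Y)$, which depends continuously on $Y$, and similarly for backward orbits. Let $Q=\bigcup Q_\sigma$, and let $\frac12Q$ and $\frac14Q$ be the unions of the rescaled boxes.

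Next we fix a trapping neighborhood $U\subset\Int U_0$ of $\Lambda$. By (F1), if $U$ and $\cU$ are small enough, then
\begin{equation}\label{e.cone}
\text{on $U\setminus\Int\tfrac14Q$, each $Y\in\cU$ is bounded away from $0$ and lies well inside $\cC$.}
\end{equation}
Any smaller trapping neighborhood would do as well.

For $x,x'\in U$ write $x\sim_Yx'$ if $\varphi^Y_s(x')\in\cF^s_Y(\varphi^Y_t(x))$ for some $s,t\ge0$. By (F3) this is an equivalence relation, and its classes are the \emph{weak stable leaves}. A union of leaves is called \emph{saturated}, and $\Sat_Y(B)$ is the union of the leaves that meet $B$. Saturated sets are forward invariant, and we call them open if they are open in $U$. By the continuity in (F3), for every open set $B\subset\Int U$,
\begin{equation}\label{e.open}
\{(x,Y):x\in\Sat_Y(B)\}\ \text{ is open in }U\times\cU .
\end{equation}
These definitions and \eqref{e.open} apply equally in any trapping region whose maximal invariant set is sectional-hyperbolic. Whether $x\sim_Yx'$ depends only on $Y$ and on $\dim E^s$, and not on the trapping region.

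\begin{lemma}\label{l.cross}
There are $c_0,\rho_*>0$ with the following property. Let $S$ be a compact manifold with corners of dimension $\dim E^{cu}$, let $o\in S$, and let $\Psi:S\to U$ be a $C^1$ immersion tangent to $\cC$. Suppose that the image of every path from $o$ to $\partial S$ has length at least $\rho$, where $\rho\le\rho_*$. Then $\Psi(S)$ meets $\cF^s_Y(e)$ for all $Y\in\cU$ and all $e\in B(\Psi(o),c_0\rho)$.
\end{lemma}

\begin{proof}
In the exponential chart at $\Psi(o)$, compose $\Psi$ with the projection to $E^{cu}$ along $E^s$. This is a local diffeomorphism, and the projection changes the length of curves tangent to $\cC$ by a bounded factor. Lifting radial segments, we see that $\Psi(S)$ contains a graph of small slope over a ball in $E^{cu}$ of radius comparable to $\rho$. The leaf $\cF^s_Y(e)$ is a graph of small slope over a ball in $E^s$. If $c_0$ is small, the two graphs meet by the contraction principle.
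\end{proof}

In particular we may fix a small ball $B_\gamma$, centered at a point of $\gamma$, such that
\begin{equation}\label{e.Bgamma}
\text{every point of $\Sat(B_\gamma)$ is equivalent to a point of $W^u(\gamma)\subset\Lambda\setminus\Sing(X)$.}
\end{equation}

\subsection{The growth of saturated sets}
For a large constant $T$, to be fixed in the next lemma, put
\begin{align*}
t_Y(x)&=\inf\{t\ge T:\varphi^Y_t(x)\notin\Int Q\},\\
\Gamma_Y&=\{x\in U\setminus\Int\tfrac14Q:\ \varphi^Y_t(x)\in Q\text{ for all }t\ge2T\}.
\end{align*}
We call the passage from $x$ to $\varphi^Y_{t_Y(x)}(x)$ a \emph{step}. A ball contained in a saturated set grows at each step, unless it meets the compact set $\Gamma_Y$.

\begin{lemma}\label{l.step}
There are $T,\rho_0>0$ such that the following holds for all $Y\in\cU$. Let $O$ be saturated for $Y$, let $x\in U\setminus\Int\frac12Q$, and let $0<\rho\le\rho_0$. If $B(x,\rho)\subset O\setminus\Gamma_Y$, then $t_Y(x)<\infty$ and
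\[
B\big(\varphi^Y_{t_Y(x)}(x),8\rho\big)\subset O .
\]
\end{lemma}

\begin{proof}
We choose $T\ge t_0+2$ first and $\rho_0$ afterwards. Below, $c$ denotes positive constants that do not depend on $T$, $x$, $\rho$ or $Y$. By \eqref{e.cone} there is a disc $\Delta\subset B(x,\rho)$ centered at $x$, of radius $\rho/2$ and dimension $\dim E^{cu}-1$, nearly orthogonal to $Y$, such that $T_y\Delta\oplus\RR Y(y)\subset\cC$ for all $y\in\Delta$.

We claim that there are a hypersurface $\Sigma$, uniformly transverse to $Y$, and a $C^1$ function $\theta:\Delta\to[T-1,\infty)$, such that $\theta(x)=t_Y(x)$ and $\varphi^Y_{\theta(y)}(y)\in\Sigma$. If $t_Y(x)\le3T$, take for $\Sigma$ a normal disc at the end of the step and use the implicit function theorem. Suppose $t_Y(x)>3T$. The orbit of $x$ stays in one box $Q_\sigma$ during $[T,3T]$, so $\varphi^Y_{2T}(x)\in\frac12Q$ if $T$ is large. Hence $\varphi^Y_{2T}(\Delta)\subset\Int Q_\sigma$ if $\rho_0$ is small. Since $\Delta$ misses $\Gamma_Y$ and $\frac14Q$, every point of $\varphi^Y_{2T}(\Delta)$ leaves $Q_\sigma$. We take for $\Sigma$ the exit face and for $\theta$ the first exit time after $2T$. This proves the claim.

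Define $\Psi:\Delta\times[-1,1]\to O$ by $\Psi(y,s)=\varphi^Y_{\theta(y)+s}(y)$. The vector $D\Psi(v,a)$ differs from $D\varphi^Y_{\theta(y)+s}(v)$ by a multiple of $Y$. Applying (F4) to the plane spanned by $v$ and $Y(y)$, we get
\[
\|Y\|_{C^0}\,|D\Psi(v,a)|\ \ge\ |D\Psi(v,a)\wedge Y|\ \ge\ e^{\lambda(T-2)}|v\wedge Y(y)|\ \ge\ c\,e^{\lambda T}|v| .
\]
Also $D\Psi(v,a)=D\Psi(v,0)+aY$, and $D\Psi(v,0)$ is tangent to $\varphi^Y_s(\Sigma)$. So $|D\Psi(v,a)|\ge c|a|$.

Thus $\Psi$ is an immersion, it is tangent to $\cC$ by (F4), and any path from $(x,0)$ to the boundary has an image of length at least $c\min\{e^{\lambda T}\rho,1\}$. Choose $T$ with $c_0c\,e^{\lambda T}\ge8$. For small $\rho_0$ the ball $B(\Psi(x,0),8\rho)$ lies in $U$, since $U$ is trapping. By Lemma~\ref{l.cross} it lies in $O$.
\end{proof}

The next lemma is a variant of the growth of center-unstable discs in~\cite[Section 4]{CY}.

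\begin{lemma}\label{l.balls}
There are finitely many balls $B_1,\dots,B_m\subset U$ such that, for every $Y\in\cU$, every nonempty open set saturated for $Y$ contains one of them.
\end{lemma}

\begin{proof}
The set $\Gamma_Y$ lies in the union of the discs $\varphi^Y_{-2T}(W^s_\loc(\sigma_Y))$. These are disjoint compact $C^1$ discs of positive codimension, continuous in $Y$. After reducing $\rho_0$, every ball of radius $\rho\le\rho_0$ therefore contains a ball of radius $\rho/4$ that misses $\Gamma_Y$.

Let $O$ be nonempty, open and saturated. The stable manifolds of the singularities are meagre, so $O$ contains a ball $B(x,\rho)$ with $x\notin\Int Q$. If $\rho\le\rho_0$, apply Lemma~\ref{l.step} to a ball of radius $\rho/4$ in $B(x,\rho)\setminus\Gamma_Y$. We get a ball $B(x',2\rho)\subset O$ with $x'\notin\Int Q$. Repeating this, we find a ball of radius $\rho_0$ in $O$. It remains to choose the $B_j$ so that each ball of radius $\rho_0$ in $U$ contains one of them.
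\end{proof}

\begin{proposition}\label{p.star}
If $\Lambda$ is a Lorenz attractor, then $\Lambda^*$ is invariant, open and dense in $\Lambda$.
\end{proposition}

\begin{proof}
Let $\cO$ be the family of open saturated sets that meet $\Lambda$. A regular point of $\Lambda$ lies in $\Lambda^*$ if and only if it lies in every member of $\cO$. Each member meets $\Lambda$ in a nonempty open invariant set, which is dense by transitivity. So $\cO$ is closed under finite intersections.

If for each $j$ some $O_j\in\cO$ did not contain $B_j$, then $\bigcap_jO_j$ would contradict Lemma~\ref{l.balls}. Hence some $B_j$ is contained in every member of $\cO$. In particular $B_j\subset\Sat(B_\gamma)$, so $\Sat(B_j)$ meets $\Lambda$ by \eqref{e.Bgamma}. Thus $\Sat(B_j)$ is the smallest member of $\cO$, and $\Lambda^*=(\Sat(B_j)\cap\Lambda)\setminus\Sing(X)$.
\end{proof}

\section{The specification property}\label{s.spec}

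In this section $\Lambda$ is a Lorenz attractor of $X\in\sX^1(\bM)$ and $\phi$ is H\"older continuous. For $\ell\ge1$ consider the compact set
\[
\Lambda_\ell=\{x\in\Lambda:\ |X(x_{-t})|\ge\ell^{-1}e^{-\lambda t/8}\text{ for all }t\ge0\}.
\]
If $\mu$ is invariant and $\mu(\Sing(X))=0$, then $\mu(\bigcup_\ell\Lambda_\ell)=1$. Indeed, the derivative of $\log|X|$ along the flow is bounded. So $\frac1t\log|X(x_{-t})|$ converges almost everywhere by the ergodic theorem, and the limit is $0$ by recurrence.

\begin{theorem}\label{t.spec}
Every compact set $A\subset\Lambda^*\cap\Lambda_\ell$ has specification with bounded loss.
\end{theorem}

We need two estimates in which distances are measured relative to the flow speed, as in Liao's theory~\cite{Liao,GY}. Both are of a standard type; compare~\cite{PYYb}.

\begin{lemma}\label{l.stable}
There are $C,\vep_1>0$ and $\chi\in(0,\lambda/4]$ such that, for every regular $x\in\Lambda$ and every $y\in\cF^s(x)$ with $d(x,y)\le\vep_1$,
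\[
\frac{d(x_t,y_t)}{|X(x_t)|}\le Ce^{-\chi t}\,\frac{d(x,y)}{|X(x)|}\qquad\text{for all }t\ge0 .
\]
\end{lemma}

\begin{proof}
By domination and (F1) there is a large $T_0$ with $\|D\varphi_{T_0}|_{E^s_x}\|\le\frac14|X(x_{T_0})|/|X(x)|$ for all regular $x\in\Lambda$. The right side is bounded away from zero. So for small $\vep_1$ the quotient in the statement is at least halved at each multiple of $T_0$. Gronwall's inequality handles the intermediate times.
\end{proof}

\begin{lemma}\label{l.unstable}
Given $\ell\ge1$ and $\eta>0$ there is $\rho>0$ with the following property. For all $y\in\Lambda_\ell$ and $e\in B(y,\rho)$ there are $z\in\Lambda$ and $\theta\in[-1,1]$ such that $z_\theta\in\cF^s(e)$ and
\[
d(z_{-t},y_{-t})\le\eta\,e^{-\lambda t/4}\,|X(y_{-t})|\qquad\text{for all }t\ge0 .
\]
\end{lemma}

\begin{proof}
For regular $x\in\Lambda$ let $\cN_x=X(x)^\perp$ and $F_x=E^{cu}_x\cap\cN_x$. The scaled linear Poincar\'e flow $\psi^*_t:\cN_x\to\cN_{x_t}$ is $D\varphi_t$, followed by the orthogonal projection and by multiplication by $|X(x)|/|X(x_t)|$. The projection of $E^s$ and the bundle $F$ form a dominated splitting for it. Fix a large $T_0\geq t_0$ with $e^{\lambda T_0/2}\ge2$. The area expansion of the planes containing $X$ gives
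\[
\|\psi^*_{-T_0}|_{F_x}\|\le e^{-\lambda T_0}\,\frac{|X(x)|^2}{|X(x_{-T_0})|^2}.
\]

Use the charts $v\mapsto\exp_x(|X(x)|v)$, $v\in\cN_x$. Liao's estimates (see~\cite[Section 2]{GY}) say the following. In these charts the holonomy $\mathcal P_x$ along the flow, from the normal disc at $x$ to the one at $x_{-T_0}$, is defined on a ball of uniform radius. Its derivative at $0$ is $\psi^*_{-T_0}$, the derivatives $D\mathcal P_x$ are bounded and equicontinuous uniformly in $x$, and the travel time of $v$ is $-T_0+O(|v|)$. The plaque family theorem~\cite[Theorem 5.5]{HPS} then provides a locally invariant family of $C^1$ discs $\Delta_x\subset\cN_x$ through $0$. They are graphs over a ball of uniform radius in $F_x$, with slope as small as we wish. Reducing the radius, we have $|\mathcal P_x(v)|\le2\|\psi^*_{-T_0}|_{F_x}\|\,|v|$ for $v\in\Delta_x$.

Let $y\in\Lambda_\ell$ and $v\in\Delta_y$ with $|v|\le\beta$, where $\beta=\beta(\ell,\eta)$ is small. By induction, the successive images $v_n\in\Delta_{y_{-nT_0}}$ of $v$ are all defined, and
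\[
|v_n|\le e^{-\lambda nT_0/2}\frac{|X(y)|^2}{|X(y_{-nT_0})|^2}\,|v|\le\ell^2\|X\|_{C^0}^2\,e^{-\lambda nT_0/4}\beta .
\]
Write the travel time of $v_n$ as $-T_0+\theta_n$, with $\theta_n=O(|v_n|)$. Let $z$ be the image of $\exp_y(|X(y)|v)$ under the flow at time $\sum_n\theta_n$. Then $z_{-nT_0}$ is obtained from the point with coordinate $v_n$ by flowing for time $\sum_{j\ge n}\theta_j$. For small $\beta$ this gives the required inequality and $|\sum_n\theta_n|\le1/2$. The backward orbit of $z$ stays near the attracting set $\Lambda$, so $z\in\Lambda$.

Finally, flow the disc $\{\exp_y(|X(y)|v):v\in\Delta_y,\ |v|\le\beta\}$ for a short time in both directions. The result is a disc tangent to $\cC$ whose size is bounded below in terms of $\ell$ and $\eta$. By Lemma~\ref{l.cross} it meets $\cF^s(e)$ for all $e$ in a ball of uniform radius $\rho$ around $y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.spec}]
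Let $\delta>0$. Take a small $\eta>0$, such that in particular $d(z,x)\le\eta|X(x)|$ implies $|X(z)|\ge|X(x)|/2$.

\smallskip
\emph{Step 1: one transition.} We claim that there is $\tau_0$ such that, for all $y\in\Lambda_{2\ell}$ and $x\in A$, there are $z\in\Lambda$ and $g\in[-\tau_0,\tau_0]$ with
\begin{align}
d(z_{-t},y_{-t})&\le\eta\,e^{-\chi t}|X(y_{-t})| &&(t\ge0),\label{e.past}\\
d(z_{g+u},x_u)&\le\eta\,e^{-\chi(u-\tau_0)}|X(x_u)| &&(u\ge\tau_0).\label{e.future}
\end{align}
Let $\rho$ be given by Lemma~\ref{l.unstable} for $2\ell$ and $\eta$. Choose finitely many balls centered in $\Lambda$ such that each $B(y,\rho)$, $y\in\Lambda$, contains one of them. Since $x\in\Lambda^*$, each of these balls contains a point $e$ with $e_s\in\cF^s(x_t)$ for some $s,t\ge0$. For a fixed ball and fixed $s,t$ this is an open condition on $x$. By compactness of $A$ we may take $s$ and $t$ uniformly bounded.

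Apply Lemma~\ref{l.unstable} to such an $e\in B(y,\rho)$. This gives $z$, $\theta$ and \eqref{e.past}. Put $g=\theta+s-t$. For some uniformly bounded $u_0\geq0$, the point $z_{g+u_0}$ lies in $\cF^s(x_{u_0})$ within $\vep_1$ of $x_{u_0}$. The speed $|X(x_{u_0})|$ is bounded below, so Lemma~\ref{l.stable} gives \eqref{e.future} for a large uniform $\tau_0$.

\smallskip
\emph{Step 2: return to $\Lambda_{2\ell}$.} There is $\tau_1>\tau_0+1$ such that, if moreover $n\ge\tau_1$ and $x_n\in A$, then $y'=z_{g+n}$ lies in $\Lambda_{2\ell}$. Indeed, for $0\le t\le n-\tau_0$, \eqref{e.future} gives
\[
|X(y'_{-t})|\ge\tfrac12|X(x_{n-t})|\ge(2\ell)^{-1}e^{-\lambda t/8}.
\]
By \eqref{e.past} we have $z\in\Lambda_{4\ell}$, so $z_{g+\tau_0}\in\Lambda_{\ell'}$ for some $\ell'=\ell'(\ell,\tau_0)$. For $t\ge n-\tau_0$ this gives $|X(y'_{-t})|\ge(\ell')^{-1}e^{\lambda(n-\tau_0)/8}e^{-\lambda t/8}$, which suffices when $n$ is large.

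\smallskip
\emph{Step 3: concatenation.} Let $(x^j,n_j)$, $1\le j\le k$, be as in Definition~\ref{d.spec}, with $n_j\ge\tau_1$. Start with $y^1=x^1$ and $s_0=0$, and write $b_j=s_{j-1}+n_j$. Given $y^j$ with $y^j_{b_j}\in\Lambda_{2\ell}$, apply Step 1 to $y^j_{b_j}$ and $x^{j+1}$, and put $y^{j+1}=z_{-b_j}$ and $s_j=b_j+g$. Step 2 allows us to continue. At the end put $y=y^k$ and $s_k=b_k$.

We have $b_{j+1}-b_j\ge1$. Summing \eqref{e.past} over the later transitions and using \eqref{e.future}, we obtain
\[
d(y_{s_{j-1}+u},x^j_u)\le C'\eta\,\big(e^{-\chi(u-\tau_0)}+e^{-\chi(n_j-u)}\big)\qquad(\tau_0\le u\le n_j),
\]
where $C'=\|X\|_{C^0}/(1-e^{-\chi})$. If $2C'\eta<\delta$, then (a) and (b) hold for any $\tau\ge\tau_1$. Since $\phi$ is H\"older and bounded, the same estimate bounds $|\Phi(y_{s_{j-1}},s_j-s_{j-1})-\Phi(x^j,n_j)|$ by a uniform constant. So (c) holds for large $\tau$.
\end{proof}

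\begin{proof}[Proof of Theorem~\ref{m.erg}]
The first assertion is Proposition~\ref{p.star}. By ergodic decomposition it is enough to compare two ergodic equilibrium states with $\mu_i(\Lambda^*)=1$. For large $\ell$ there is a compact set $A\subset\Lambda^*\cap\Lambda_\ell$ of positive measure for both. The flow on $\Lambda$ is entropy expansive, so $\mu_1=\mu_2$ by Theorems~\ref{t.spec} and~\ref{t.crit}. An ergodic measure of full support gives full measure to the open invariant set $\Lambda^*$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{m.conj}]
An open saturated set that meets $\Lambda$ meets $W^s(\gamma)$, so it contains $\gamma$. It then contains a neighborhood of $\gamma$, hence $W^u(\gamma)$, hence every regular point of $\Lambda$. So $\Lambda^*=\Lambda\setminus\Sing(X)$, and Theorem~\ref{m.erg} applies.
\end{proof}

\section{Density of the leaves in the $C^r$ topology}\label{s.generic}

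Fix $1\le r\le\infty$. We will deduce Theorem~\ref{m.top} from the following statement.

\begin{theorem}\label{t.generic}
For every $X$ in a residual subset of $\sX^r(\bM)$ and every sectional-hyperbolic quasi-attractor $\Lambda$ of $X$, there are a trapping neighborhood $U'$ of $\Lambda$ and a $C^1$ neighborhood $\cU'$ of $X$ such that the following holds for all $Y\in\cU'$. The set $\Lambda_Y=\bigcap_{t\ge0}\varphi^Y_t(U')$ is a homoclinic class, and the weak stable leaf of each regular point of $\Lambda_Y$ is dense in $U'$.
\end{theorem}

\subsection{The residual set}
Let $\cB$ be a countable basis of $\bM$ closed under finite unions. Given $B,B',B''\in\cB$ and an integer $i$, consider the vector fields $Y$ that have a trapping region containing $\overline{B}\cup\overline{B'}$ in its interior, whose maximal invariant set is sectional-hyperbolic with $\dim E^s=i$. Among these:
\begin{itemize}
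\item $\cW_i(B,B')$ consists of those for which $\overline{B'}\subset\Sat_Y(B)$;
\item $\cW_i(B,B',B'')$ consists of those for which some point of $B'\cap\Sat_Y(B)$ converges to a singularity and has the closure of its forward orbit in $B''$.
\end{itemize}
These sets are $C^1$ open, by \eqref{e.open} and the continuity of stable manifolds. For a hyperbolic singularity $\sigma$ with continuation $\sigma_Y$, let $C^+(\sigma_Y)$ be the set of points attainable from $\sigma_Y$ by arbitrarily fine chains of $Y$. This compact set varies upper semicontinuously with $Y$.

We call $X\in\sX^r(\bM)$ \emph{generic} if, with respect to the $C^r$ topology:
\begin{enumerate}[label=(G\arabic*)]
\item $X$ is Kupka--Smale;
\item $X$ is not on the boundary of any of the sets $\cW_i(B,B')$ or $\cW_i(B,B',B'')$;
\item for each singularity $\sigma$, the map $Y\mapsto C^+(\sigma_Y)$ is continuous at $X$, and $X$ is not on the boundary of the open set of those $Y$ for which $\sigma_Y$ lies in a sectional-hyperbolic attracting set.
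\end{enumerate}
Boundaries of open sets are nowhere dense, and semicontinuous compact-valued maps are continuous on a residual set. Together with the Kupka--Smale theorem, this shows that generic vector fields form a residual set.

Until the end of the proof of Theorem~\ref{t.generic}, $X$ is generic, $\Lambda$ is a sectional-hyperbolic quasi-attractor, and we use the notation of Section~\ref{s.leaves}.

For a singularity $\sigma\in\Lambda$, take a locally invariant $C^1$ disc $W^{cu}_\loc(\sigma)$ tangent at $\sigma$ to $E^{cu}_\sigma$~\cite{HPS}. We choose it so small that it lies in $\Int(U\cap Q)$ and is tangent to $\cC$. It contains a neighborhood of $\sigma$ in $W^u(\sigma)$ as a hypersurface. It meets $W^s_\loc(\sigma)$ in a curve $J^-\cup\{\sigma\}\cup J^+$, where $J^\pm$ are pieces of orbits. Near $\sigma$, each strong stable leaf in $W^s_\loc(\sigma)$ crosses this curve once. So $U\cap W^s(\sigma)$ is the union of the leaf of $\sigma$ and the weak stable leaves of $J^+$ and $J^-$. We call the last two the \emph{sides} of $\sigma$. They are relatively open in $U\cap W^s(\sigma)$, for the intrinsic topology of $W^s(\sigma)$.

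On the leaf of $\sigma$ the vector field is tangent to the strong stable foliation, so this leaf misses $\Gamma=\Gamma_X$ by \eqref{e.cone}. Hence the sides cut $\Gamma$ into finitely many compact pieces, and $\Gamma\cap O$ is compact for every saturated set $O$.

Fix $B\in\cB$ that meets $\Lambda$, with $\overline B\subset\Int U$. Put
\[
O_Y=\Sat_Y(B),\qquad O=O_X,\qquad D_Y(x)=\min\{1,\dist(x,\bM\setminus O_Y)\}.
\]
The function $D_Y$ is $1$-Lipschitz. If $L$ bounds the Lipschitz constants of the fields in $\cU$, forward invariance gives
\begin{equation}\label{e.Dlip}
D_Y(\varphi^Y_t(x))\ge e^{-Lt}D_Y(x)\qquad(t\ge0).
\end{equation}

\begin{lemma}\label{l.cont}
Let $Y_n\to X$ in $\sX^r(\bM)$ and $x^n\to x$.
\begin{enumerate}
\item If $\inf_nD_{Y_n}(x^n)>0$, then $x\in O$.
\item If $x^n\in\Gamma_{Y_n}\cap O_{Y_n}$ for all $n$, then $x\in\Gamma\cap O$.
\end{enumerate}
\end{lemma}

\begin{proof}
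Let $i=\dim E^s$. In (1), take a small $B'\in\cB$ containing $x$. Then $Y_n\in\cW_i(B,B')$ for large $n$, so $X\in\cW_i(B,B')$ by (G2).

In (2), clearly $x\in\Gamma$, so $x$ lies in a side $S$ of some $\sigma$. Take $B''\in\cB$ with $\sigma\in B''\subset Q_\sigma$, and $t>0$ such that $x_u\in B''$ for all $u\ge t$. Take a small $B'\in\cB$ containing $x_t$, with $B'\cap W^s_\loc(\sigma)\subset S$. For large $n$, the point $\varphi^{Y_n}_t(x^n)$ shows that $Y_n\in\cW_i(B,B',B'')$. By (G2), $X$ lies in this set as well. So $O$ meets the leaf $S$, and therefore contains it.
\end{proof}

\subsection{The perturbation}
If $O$ contains a side of $\sigma$, then it contains a one-sided collar of $W^u(\sigma)$. A perturbation of size $a$ pushes this collar over a given orbit of $W^u(\sigma)$, to a depth proportional to $a$. Each later passage through the support of the perturbation costs $O(a)$ in depth. When the support is thin, Lemma~\ref{l.step} gains more than this between passages. The support is fixed before $a$ tends to $0$, and this is why the perturbation is $C^r$ small.

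\begin{proposition}\label{p.perturb}
If $O$ contains a side of $\sigma$, then $W^u(\sigma)\setminus\{\sigma\}\subset O$.
\end{proposition}

\begin{proof}
Say $J^+\subset O$, and suppose that some $z\in W^u(\sigma)\setminus\{\sigma\}$ is not in $O$. The whole orbit of $z$ lies in the compact set $\Lambda\setminus O$, and we may take $z$ close to $\sigma$ in the local unstable manifold. All singularities of $\Lambda$ have the same index by (F1), so by (G1) no regular orbit of $\Lambda$ joins two of them, or one of them to itself. Hence $z_t\notin Q$ for arbitrarily large $t$. Fix $0<t_1<t_2<t_*$ such that $z_t\notin Q$ for $t\in[t_1,t_*]$, and put
\[
I=\{z_t:t_1\le t\le t_2\},\qquad z^*=z_{t_*}.
\]

\emph{Step 1: the collar.} Let $H$ be the open half of $W^{cu}_\loc(\sigma)$ that is bounded by the local unstable manifold and contains $J^+$. Pick a point of $J^+$ close to $\sigma$. By \eqref{e.open}, some neighborhood of this point lies in $O_Y$ for all $Y$ near $X$. The flow on $W^{cu}_\loc(\sigma)$ is a saddle with stable manifold $J^-\cup\{\sigma\}\cup J^+$. So the backward orbit of any point of $H$ close enough to $z$ reaches that neighborhood without leaving $Q$. Thus there is $\zeta>0$ such that
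\begin{equation}\label{e.collar}
H\cap B(z,\zeta)\subset O_Y\quad\text{for all $Y$ near $X$ with $Y=X$ on $Q$.}
\end{equation}

\emph{Step 2: the push.} Let $v$ be the unit vector at $z$ that is tangent to $W^{cu}_\loc(\sigma)$, is orthogonal to $W^u(\sigma)$, and points into $H$. Choose a $C^\infty$ vector field $Z$, vanishing on $\{z_t:0\le t\le t_*\}\setminus I$, such that
\[
-\int_0^{t_*}D\varphi_{-t}\,Z(z_t)\,dt=v .
\]
This is possible because the left side is linear in $Z$, and fields concentrated near one interior point of $I$ give a dense set of values. Let $V$ be an open neighborhood of $I$ disjoint from $Q$, to be specified in Step 3. Let $b:\bM\to[0,1]$ be smooth, equal to $1$ on $I$ and supported in $V$. Put
\[
Y_a=X+a\,bZ,\qquad D_a=D_{Y_a}\qquad(a>0).
\]
For fixed $V$ and $b$ we have $Y_a\to X$ in $\sX^r(\bM)$ as $a\to0$.

In a chart at $z$, variation of constants gives $\varphi^{Y_a}_{-t_*}(z^*)=z+av+o(a)$. The set in \eqref{e.collar} contains a disc tangent to $\cC$, of radius $a/2$, centered at a point $z+av+o(a)$. By Lemma~\ref{l.cross}, $D_a(\varphi^{Y_a}_{-t_*}(z^*))\ge c_0a/4$ for small $a$. By \eqref{e.Dlip},
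\begin{equation}\label{e.start}
D_a(z^*)\ge c_1a,\qquad c_1=c_0e^{-Lt_*}/4 .
\end{equation}
Also $\|Y_a-X\|_{C^0}\le a\|Z\|_{C^0}$. So \eqref{e.Dlip} and Gronwall's inequality give, along the orbits of $X$,
\begin{equation}\label{e.loss}
D_a(x_t)\ge c_2D_a(x)-C_2a\qquad(0\le t\le T+t_*).
\end{equation}
The positive constants $c_1$, $c_2$ and $C_2$ do not depend on $V$ or $b$.

\smallskip
\emph{Step 3: the choice of $V$ and $a$.} Choose $k$ with $c_28^k\ge2+C_2/c_1$. Choose times $0=u_0<u_1<\dots<u_k$ with $u_j-u_{j-1}\ge T$ and $z^*_{u_j}\notin Q$. The orbit of $z$ is not periodic, so the arc $\{z^*_u:0\le u\le u_k\}$ misses $I$. Hence we can choose a neighborhood $V^*$ of $z^*$, and then $V$, such that:
\begin{enumerate}[label=(\roman*)]
\item for $x\in V^*$ we have $x_u\notin V$ for $0\le u\le u_k$, and $x_{u_j}\notin Q$ for $0\le j\le k$;
\item the $X$-orbit of every point of $V$ reaches $V^*$ within time $t_*$.
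\end{enumerate}

Take $0<\rho_1\le\min\{\rho_0,1\}$ such that the disjoint compact sets $\Gamma\cap O$ and $\Lambda\setminus O$ are more than $2\rho_1$ apart. By Lemma~\ref{l.cont}, for all small $a$ we have $D_a<\rho_1$ on $\Lambda\setminus O$, and the set $\Gamma_{Y_a}\cap O_{Y_a}$ is at distance more than $\rho_1$ from $\Lambda\setminus O$. Fix such an $a$ for which \eqref{e.start} holds. Then
\begin{equation}\label{e.avoid}
B(x,D_a(x))\subset O_{Y_a}\setminus\Gamma_{Y_a}\qquad\text{for all }x\in\Lambda\setminus O .
\end{equation}

\emph{Step 4: the depth grows without bound.} We follow the $X$-orbit of $z$. Let $x\notin\Int Q$ be a point of this orbit. Call the step from $x$ \emph{free} if $x_u\notin V$ for $0\le u\le T$. The rest of a step takes place in $Q$, so a free step is the same for $X$ and for $Y_a$. By \eqref{e.avoid} and Lemma~\ref{l.step} for $Y_a$, a free step multiplies $D_a$ by at least $8$.

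Suppose that $x\in V^*$ lies on the orbit of $z$ and $D_a(x)\ge c_1a$. Take successive steps from $x$. By (i) and induction, for $j\le k$ the $j$-th step ends no later than time $u_j$. So the first $k$ steps are free. Since $D_a$ is bounded, some later step is not free. From the beginning of the first such step, the orbit reaches a point $x'\in V^*$ within time $T+t_*$, by (ii). Then \eqref{e.loss} gives
\[
D_a(x')\ge c_28^kD_a(x)-C_2a\ge2D_a(x).
\]
By \eqref{e.start} we can start at $x=z^*$ and repeat this indefinitely. This is impossible, because $D_a\le1$.
\end{proof}

\subsection{Saturated sets contain all regular points}

\begin{proposition}\label{p.all}
Every open saturated set that meets $\Lambda$ contains $\Lambda\setminus\Sing(X)$.
\end{proposition}

\begin{proof}
It suffices to treat the sets $O=\Sat(B)$ considered above. Write $D=D_X$. Every regular orbit in $\Lambda$ has a point outside $Q$, and regular points are dense in $\Lambda$. So we can fix $x^*\in(O\cap\Lambda)\setminus Q$, and it is enough to prove $\Lambda\subset O\cup Q$.

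Call $g:[0,\infty)\to\Lambda$ an \emph{$\vep$-pseudo-orbit} if $d(g(s+u),\varphi_u(g(s)))\le\vep$ for all $s\ge0$ and $0\le u\le1/\vep$. By chain transitivity, for every $\vep$ each point of $\Lambda$ lies on an $\vep$-pseudo-orbit starting at $x^*$. We show that for small $\vep$ these pseudo-orbits stay in $O\cup Q$.

Let $\mathcal S$ be the set of singularities that have a side in $O$. Let $\Xi$ be the set of points of $\bigcup_{\sigma\in\mathcal S}\partial Q_\sigma$ whose backward orbit stays in $Q$. It is compact, and it lies in $O\cap\Lambda$ by Proposition~\ref{p.perturb}. Take $\rho_1\le\rho_0$, smaller than the distance from $\frac12Q$ to $\bM\setminus\Int Q$, such that $D>2\rho_1$ on $\Xi\cup\{x^*\}$.

There are an open neighborhood $V$ of $\mathcal S$ and $\vep_2>0$ with the following property: an $\vep_2$-pseudo-orbit that enters $V$ then stays in $Q$, either forever or until it comes within $\rho_1$ of $\Xi$. Indeed, suppose $g(s)\in V$, and let $s'$ be the infimum of the later times at which $g\notin Q$. As $V$ and $\vep_2$ shrink, $s'-s$ tends to infinity. So every limit of such points $g(s')$ lies in $\partial Q_\sigma$ for some $\sigma\in\mathcal S$ and has its backward orbit in $Q$.

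Choose $T_1>0$ and $0<\rho\le\rho_1$ such that $\varphi_{T_1}$ maps the closed $\rho$-neighborhood of the compact set $\Gamma\cap O$ into $V$. Consider the compact sets
\[
G=\{x\in\Lambda\setminus\Int\tfrac12Q:\ D(x)\ge\rho\},\qquad G'=\{x\in G:\ \dist(x,\Gamma\cap O)\ge\rho\}.
\]
For $x\in G'$ we have $B(x,\rho)\subset O\setminus\Gamma$. In particular $x_u\notin Q$ for some $u\ge2T$, so by compactness $t_X$ is bounded on $G'$. Let $T_2\ge T_1$ be a bound. Take $\vep<\min\{\vep_2,\rho,1/T_2\}$ so small that the closed $\vep$-neighborhood of $\bigcup_{0\le t\le T_2}\varphi_t(G)$ lies in $O$, and that of $\varphi_{T_1}(G\setminus G')$ lies in $V$.

Let $g$ be an $\vep$-pseudo-orbit with $g(s)\in G$. Then $g$ stays in $O$ during $[s,s+T_2]$. If $g(s)\in G'$, Lemma~\ref{l.step} shows that $g(s+t_X(g(s)))\in G$. Otherwise $g(s+T_1)\in V$. From then on $g$ stays in $Q$, either forever or until it comes within $\rho_1$ of $\Xi$, and at that time it is in $G$. Since $x^*\in G$, induction completes the proof.
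\end{proof}

\subsection{Robustness and the end of the proof}

\begin{proof}[Proof of Theorem~\ref{t.generic}]
By Proposition~\ref{p.all}, the open set $\Sat(B_\gamma)$ contains $\Lambda\setminus\Sing(X)$. So there is a trapping neighborhood $U'\subset U$ of $\Lambda$ such that the compact set $K=U'\setminus\Int Q$ lies in $\Sat(B_\gamma)$. By \eqref{e.Bgamma}, each point of $K$ is equivalent to a regular point of $\Lambda$. Any ball $B\subset U'$ contains a point whose forward orbit meets $K$. So $\Sat(B)$ meets $\Lambda$, and Proposition~\ref{p.all} gives $K\subset\Sat(B)$.

Apply Lemma~\ref{l.balls} with $U'$ in place of $U$, to get balls $B_1,\dots,B_m\subset U'$. By \eqref{e.open} and compactness, $K\subset\Sat_Y(B_j)$ for all $j$ and all $Y$ in a $C^1$ neighborhood $\cU'$ of $X$. For such $Y$ and any ball $B\subset U'$, the set $\Sat_Y(B)$ contains some $B_j$, and hence contains $K$. In other words, the $Y$-leaf of every point of $K$ is dense in $U'$. Every regular orbit of $\Lambda_Y$ meets $K$, which proves the assertion about leaves.

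The rest follows the lines of~\cite{CY}. Let $\gamma_Y$ be the continuation of $\gamma$. By Lemma~\ref{l.cross}, a dense leaf meets every open piece of $W^u(\gamma_Y)$, and strong stable leaves are transverse to $W^u(\gamma_Y)$. Applied to the leaf $U'\cap W^s(\gamma_Y)$, this shows that $\overline{W^u(\gamma_Y)}\subset\Lambda_Y$ is the homoclinic class of $\gamma_Y$. By compactness, it also gives $t'$ such that $\cF^s_Y(\varphi^Y_{t'}(x))$ meets $W^u(\gamma_Y)$ for all $x\in K$. Since strong stable leaves contract, every point of $\Lambda_Y$ whose backward orbit visits $K$ at arbitrarily large times lies in $\overline{W^u(\gamma_Y)}$.

Any other point of $\Lambda_Y$ lies in $W^u(\sigma_Y)$ for some singularity $\sigma\in\Lambda$. By (F1), $W^s(\sigma)$ meets the interior of $K$, and so does $W^s(\sigma_Y)$ if $\cU'$ is small. Hence $W^u(\gamma_Y)$ meets $W^s(\sigma_Y)$ transversally, and $W^u(\sigma_Y)\subset\overline{W^u(\gamma_Y)}$ by the inclination lemma. Thus $\Lambda_Y$ is the homoclinic class of $\gamma_Y$.
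\end{proof}

\begin{proof}[Proof of Theorem~\ref{m.top}]
Let $\cR^r$ be the $C^r$ interior of the set of vector fields that satisfy the conclusions of the theorem. It suffices to show that $\cR^r$ contains every generic $X$.

Suppose not. The singularities of fields near $X$ are hyperbolic, so there are $Y_n\to X$ and Lorenz attractors $\Lambda^n$ of $Y_n$ for which the conclusions fail. A Lorenz attractor without singularities is a transitive hyperbolic attractor, and for those the conclusions are classical. So, passing to a subsequence, $\Lambda^n$ contains $\sigma_{Y_n}$ for a fixed singularity $\sigma$ of $X$. Since $\Lambda^n$ is transitive and attracting, $\Lambda^n=C^+(\sigma_{Y_n})$.

By (G3), the sets $\Lambda^n$ converge to $\Lambda=C^+(\sigma)$ in the Hausdorff metric, so $\Lambda$ is chain transitive. By Conley's theory~\cite{Co}, $C^+(\sigma)$ is the intersection of the attracting sets that contain $\sigma$. One of these is sectional-hyperbolic, again by (G3). So $\Lambda$ is a sectional-hyperbolic quasi-attractor, and Theorem~\ref{t.generic} gives $U'$ and $\cU'$.

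For large $n$ we have $Y_n\in\cU'$ and $\Lambda^n\subset U'$. The attracting set $\Lambda^n$ is then contained in the transitive set $\Lambda_{Y_n}$, so the two are equal. By (F1) the dimension of $E^s$ is determined by the index of $\sigma$, so the weak stable leaves of $\Lambda^n$ are those of Theorem~\ref{t.generic}. That theorem now shows that $\Lambda^n$ satisfies all the conclusions of Theorem~\ref{m.top}. This contradiction proves Theorem~\ref{m.top}, and with it Theorem~\ref{m.A}.
\end{proof}

\end{document}
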